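\documentclass[11pt]{amsart}
\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\segment}[2]{\subsection{#2}\label{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Dcr}{D_{\mathrm{cris}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
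\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Calabi--Yau threefolds with few moduli and the Shafarevich conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shafarevich conjecture for Calabi--Yau threefolds with $h^{2,1}\le 2$ over any number field: only finitely many such threefolds, equipped with a very ample line bundle of given Hilbert polynomial, have good reduction outside a given finite set of primes. For $h^{2,1}=3$ we show that the threefolds of good reduction are not Zariski dense in moduli, and that they are finite in number apart from an explicit class with multiplication by an imaginary quadratic field. We assume nothing about monodromy or about the semisimplicity of Galois representations. The range $h^{2,1}\ge 4$ remains open.
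\end{abstract}

\maketitle

\section{Introduction}

\segment{i1}{}
Let $K\subset\CC$ be a number field, let $S$ be a finite set of primes of $K$, and let $\Oo_S$ be the ring of $S$-integers. By Faltings \cite{Fal83}, only finitely many polarized abelian varieties over $K$ of given dimension and degree have good reduction outside $S$. The corresponding statement for another class of polarized varieties is called the \emph{Shafarevich conjecture} for that class. It is expected whenever the varieties satisfy an infinitesimal Torelli theorem, as an instance of the Lang--Vojta conjecture; see Javanpeykar--Loughran \cite{JL17} and Javanpeykar--Litt \cite{JLi}.

\segment{i2}{}
Most known cases are reduced to Faltings's theorem by way of an auxiliary abelian variety. Andr\'e \cite{And96} treats K3 surfaces and hyperk\"ahler varieties in this way, and Javanpeykar--Loughran \cite{JL17, JL18} treat complete intersections of Hodge level at most one, several classes of Fano threefolds, and sextic surfaces. Lawrence and Venkatesh \cite{LV} introduced a different method, and used it to show that hypersurfaces of good reduction are not Zariski dense when the dimension and degree are large. Lawrence--Sawin \cite{LS} and Kr\"amer--Maculan \cite{KrM} obtain finiteness by this method for certain subvarieties of abelian varieties, where twisting by characters of the fundamental group provides an infinite supply of local systems. In general, one has the subpolynomial counting bound of Ellenberg--Lawrence--Venkatesh \cite{ELV}.

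Calabi--Yau threefolds are the next varieties with trivial canonical bundle after K3 surfaces. Their Hodge structures do not in general come from abelian varieties, and their fundamental groups are finite. If they have a single modulus, the conjecture follows from the theorems of Siegel and Faltings on curves. We are concerned here with two and three moduli.

\segment{i3}{}
By a \emph{Calabi--Yau threefold} we mean a smooth projective geometrically connected threefold $X$ with $\omega_X\cong\Oo_X$ and $H^1(X,\Oo_X)=0$. Its third cohomology has Hodge numbers $(1,b,b,1)$, where $b=h^{2,1}(X)$ is the number of moduli. Let $L$ be a very ample line bundle on $X$. We say that $(X,L)$ has \emph{good reduction outside $S$} if it extends to a smooth projective $\Oo_S$-scheme with a relatively very ample line bundle. We write
\[
\mathrm{CY}_{P,b}(K,S)
\]
for the set of $K$-isomorphism classes of such pairs with Hilbert polynomial $P$ and $h^{2,1}=b$.

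\subsection*{Theorem}
Suppose $b\le 2$. Then $\mathrm{CY}_{P,b}(K,S)$ is finite for all $K$, $S$ and $P$.

\segment{i4}{}
Suppose $h^{2,1}(X)=3$. We call $X$ \emph{unitary} if an imaginary quadratic field acts on $H^3(X(\CC),\QQ)$ by endomorphisms of the Hodge structure, with eigenspaces of Hodge numbers $(1,2,1,0)$ and $(0,1,2,1)$.

\subsection*{Theorem}
For all $K$, $S$ and $P$, all but finitely many members of $\mathrm{CY}_{P,3}(K,S)$ are unitary. Moreover, $\mathrm{CY}_{P,3}(K,S)$ is covered by finitely many algebraic families with at most two moduli each. In particular, it is not Zariski dense in any component of the moduli space.

\segment{i5}{}
We follow the method of Lawrence--Venkatesh, which, like that of Kim \cite{Kim}, compares a global Galois-theoretic invariant of an integral point with a local one. Let $\Xx\to\Bb$ be a family of Calabi--Yau threefolds over $\Oo_S$, and let $\Omega$ be a residue disk of $\Bb$ at a place $v$ with $K_v=\Qp$. There is a commuting square
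\[
\xymatrix{
\Bb(\Oo_S)\cap\Omega \ar[r]^-{\Phi_v} \ar[d]_-{y\,\mapsto\, V_y} & \Fl(D)(\Qp) \ar[d] \\
\{\mbox{representations of } G_K\}/\!\cong \ar[r]_-{\Dcr} & \{\mbox{filtered $\phi$-modules}\}/\!\cong
}
\]
in which $V_y$ is the third $p$-adic \'etale cohomology of the fiber, $D$ is the third crystalline cohomology of its reduction, $\Fl(D)$ is a flag variety, and $\Phi_v$ is the $p$-adic period map. The representations $V_y$ have only finitely many semisimplifications. This confines the integral points to the preimage of a subvariety $Z\subset\Fl(D)$. If the codimension of $Z$ is at least the number of moduli, and the monodromy is large, the Ax--Schanuel theorem of Bakker--Tsimerman \cite{BT} shows that they are not dense.

\segment{i6}{}
The difficulty is that $V_y$ is not known to be semisimple. Theorem 10.1 of \cite{LV} allows for this under numerical hypotheses on the Hodge numbers, and these fail in our case. We need a count which loses nothing. It rests on two points. First, we choose $p$ so that the Hodge numbers of \emph{every subquotient} of $V_y$ can be read off from its Frobenius eigenvalues (Proposition \ref{frob}). This combines the idea of Serre's Frobenius tori \cite{Ser81} with the use of the Hodge cocharacter to bound Frobenius centralizers in \cite[\S10]{LV}. Second, in place of a full Jordan--H\"older filtration, we use a single maximal isotropic subrepresentation $W\subset V_y$, for which $W^\perp/W$ is automatically semisimple. To work over an arbitrary number field we average over the places above $p$, as in \cite{LS}. The outcome is the bound $\codim Z\ge b$ for $b\le3$ (Proposition \ref{count}), which settles the case of symplectic monodromy (Theorem \ref{symp}).

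To pass from nondensity to finiteness we must treat every subvariety of the moduli space, whatever its monodromy. This is done in Section \ref{small}. The two theorems are deduced in Section \ref{finite}.

\segment{i7}{}
Our results fall short of the full conjecture for Calabi--Yau threefolds in two ways. We do not prove finiteness for unitary threefolds with $b=3$. And for $b\ge4$ the estimate of Section \ref{dimension} no longer gives $\codim Z\ge b$, so we obtain no statement about the whole moduli space.

\section{Period maps}

\segment{setting}{The setting}
Until the end of Section \ref{small}, $\Bb$ is a smooth quasi-projective $\Oo_S$-scheme, and $f:\Xx\to\Bb$ is a smooth projective morphism whose fibers in characteristic zero are Calabi--Yau threefolds with $h^{2,1}=b$. We assume that $K$ is Galois over $\QQ$, that $3\in\Oo_S^*$, and that the lisse sheaf $(R^3f_*\ZZ_3)/\mathrm{torsion}$ is constant modulo $3$.

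We fix a geometrically integral closed subvariety $Y\subset\Bb_K$, with smooth locus $Y^\circ$, and put
\[
\Sigma=\Bb(\Oo_S)\cap Y^\circ(K).
\]
A subset of $\Sigma$ is \emph{dense} if it is Zariski dense in $Y$. Whenever a dense set is divided into finitely many parts, one of the parts is dense.

Let $\VV=R^3f_*\QQ$. Since $H^5$ vanishes, the cup product polarizes $\VV$ up to sign. We let $r=r(Y)$ be the generic rank of the Kodaira--Spencer map of $Y^\circ$. For a Calabi--Yau threefold, contraction is an isomorphism
\[
H^1(X,T_X)\xrightarrow{\ \sim\ }\Hom(H^{3,0},H^{2,1}).
\tag{T}
\]
So $r$ is also the generic rank of the period map on $Y^\circ$.

\segment{neat}{}
A matrix over $\ZZ_3$ which is congruent to $1$ modulo $3$ has its eigenvalues in the torsion-free group $1+3\overline{\ZZ}_3$. In characteristic zero, a matrix whose eigenvalues generate a torsion-free group lies in the identity component of every algebraic group which contains it. Consequently the \emph{monodromy group} of $\VV$ on $Y^\circ$, by which we always mean the Zariski closure, is connected. It is semisimple by \cite[4.2.9]{Del71}.

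\segment{fixed}{The fixed part}
On $Y^\circ$ we write $\VV=\UU\oplus\II$, where $\II$ consists of the monodromy invariants and $\UU=\II^\perp$. Let $\overline X$ be a smooth projective compactification over $K$ of $\Xx|_{Y^\circ}$. By \cite[4.1.1]{Del71}, $\II_y$ is the image of
\[
H^3(\overline X)\to H^3(X_y).
\]
The decomposition therefore exists in \'etale and in de Rham cohomology, and is respected by the comparison isomorphisms, complex and $p$-adic. For $y\in\Sigma$ and a prime $p$, we write it as
\[
V_y=H^3(X_{y,\overline K},\Qp)=U_y\oplus I_y.
\]

\segment{padic}{The $p$-adic period map}
We recall the construction of \cite[\S3]{LV}. Let $v$ be a place with $K_v=\Qp$, where $p$ is sufficiently large. Fix a point $\bar y\in\Bb(\mathbb F_p)$. Its lifts to $\Bb(\ZZ_p)$ are the $\Qp$-points of an affinoid polydisk $\Omega$ of radius $|p|$. Let
\[
D=H^3_{\mathrm{cris}}(X_{\bar y}/\ZZ_p)\otimes\Qp .
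\]
It carries a symplectic form, and a linear Frobenius $\phi$ which multiplies the form by $p^3$. The Gauss--Manin connection identifies the third de Rham cohomology over $\Omega$ with the constant bundle with fiber $D$. The Hodge filtration then becomes a rigid analytic map
\[
\Phi_v:\Omega\to\Fl(D).
\]
Here and below, $\Fl$ denotes the variety of filtrations $F$ with $(F^j)^\perp=F^{4-j}$ and with the relevant Hodge numbers. By the crystalline comparison theorem \cite{Fal89, Tsu}, for $y\in\Sigma\cap\Omega$ we have
\[
\Dcr(V_y)\cong(D,\phi,\Phi_v(y)),
\]
compatibly with the symplectic forms.

\segment{constant}{Lemma}
Every dense subset of $\Sigma\cap\Omega$ has a dense subset on which the decomposition $D=\Dcr(U_y)\oplus\Dcr(I_y)$ is independent of $y$.

\begin{proof}
The affinoid $Y^\an\cap\Omega$ has finitely many irreducible components, and one of them contains a dense subset. Its intersection with $(Y^\circ)^\an$ is smooth and connected \cite{Con}. A class in $H^3_\dR(\overline X)$ restricts to a horizontal section there, that is, to a $D$-valued analytic function with zero differential. Such a function is constant.
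\end{proof}

\segment{AS}{Complex periods}
For the rest of this section, suppose that $\UU$ has Hodge numbers $(1,c,c,1)$ and that its monodromy group is the full symplectic group. Then
\[
r\le c<\dim\Fl(\UU_y)=\tfrac12(c^2+5c+2),
\]
the first inequality coming from \ref{setting}(T). Let $\Phi$ be the period map of $\UU$ on a small ball in $Y^\circ(\CC)$. We use Theorem 1.1 of \cite{BT} in the following form. \emph{If $Z$ is an irreducible algebraic subvariety of the flag variety, and $M$ is an irreducible component of $\Phi^{-1}(Z)$ with $\codim M<\codim Z$, then $M$ is not Zariski dense in $Y_\CC$.}

\subsection*{Lemma}
If $Z$ is closed of codimension at least $r$, then no component $M$ of $\Phi^{-1}(Z)$ is Zariski dense.

\begin{proof}
We may assume that $Z$ is irreducible and, by the theorem just quoted, that $\codim M\ge r$. The locus where $\Phi$ has rank less than $r$ is algebraic, so we may assume that it does not contain $M$. At a general point $y$ of $M$, the fiber of $\Phi$ is then smooth of codimension $r$ and locally contained in $M$. So it agrees with $M$ near $y$. Now apply the theorem to the point $\Phi(y)$, whose codimension exceeds $r$.
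\end{proof}

\segment{transfer}{Proposition}
Let $\Sigma'\subset\Sigma\cap\Omega$ be a set on which the decomposition of Lemma \ref{constant} has a constant value $D=D_U\oplus D_I$. Suppose that the filtrations $\Phi_v(y)\cap D_U$, for $y\in\Sigma'$, lie in a closed subset $Z\subset\Fl(D_U\otimes\Qpb)$ of codimension at least $r$. Then $\Sigma'$ is not dense.

\begin{proof}
This is the argument of \cite[\S9]{LV}, adapted to a singular $Y$. Suppose $\Sigma'$ is dense. We may replace $\Bb$ by an affine neighborhood of $\bar y$. Let $\widetilde Z\subset\Fl(D\otimes\Qpb)$ be the image of $Z\times\Fl(D_I\otimes\Qpb)$ under direct sum. It is closed, and defined over a finite extension $E$ of $\Qp$. Some irreducible component $C$ of the $E$-affinoid $Y^\an\cap\Phi_v^{-1}(\widetilde Z)$ contains a dense subset of $\Sigma'$. Choose $y\in\Sigma'\cap C$, and let
\[
J\subset\widehat\Oo_{Y_E,y}
\]
be the ideal generated by the pullbacks of the equations of $\widetilde Z$. The reduced ring of functions of $C$ is a noetherian domain, so it injects into its completion at $y$. A regular function on $Y_E$ which lies in $J$ therefore vanishes on $C$, and so is zero.

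Identify $D$ with $H^3_\dR(X_y/K)\otimes\Qp$. The Taylor series of $\Phi_v$ at $y$ is obtained by solving the Gauss--Manin equations formally. So it has coefficients in $K$, and is also the Taylor series of the complex period map. Choose $\iota:E\to\CC$ extending $K\subset\CC$. Then the ideal $J_\CC$ generated by $\iota(J)$ is generated by convergent series, whose zero set is the germ of $\Phi^{-1}(\iota Z)$ at $y$.

By Lemma \ref{AS} and the analytic Nullstellensatz, $J_\CC$ contains a nonzero regular function $h$ on $Y_\CC$. Write $h=\sum c_i\,\iota(h_i)$, with the $h_i$ regular on $Y_E$ and the $c_i\in\CC$ linearly independent over $\iota(E)$. Reducing modulo powers of the maximal ideal $\mathfrak m$, we find that $h_i\in J+\mathfrak m^k$ for all $k$. Hence $h_i\in J$, so $h_i=0$. This is a contradiction.
\end{proof}

\section{Frobenius eigenvalues and Hodge numbers}

\segment{faltings}{}
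For $y\in\Sigma$ and $v\notin S$, the characteristic polynomial $P_v$ of the geometric Frobenius on $V_y$ does not depend on the prime $p$ not divisible by $v$. It has integer coefficients, and its roots have absolute value $(Nv)^{3/2}$ \cite{Del74}. When $v$ has degree one, it is also the characteristic polynomial of the crystalline Frobenius \cite{KM}. By Faltings's lemma \cite[Lemma 2.3]{LV}, there are only finitely many semisimple $3$-adic representations of $G_K$ of given dimension which are unramified outside $S$ and whose Frobenius polynomials are integral and pure of a given weight.

So $\Sigma$ is a finite union of sets on which all the $P_v$ are constant. We fix one of these, $\Sigma_1$. For each $p$, the semisimplification $R_p$ of $V_y$ is then independent of $y\in\Sigma_1$.

\segment{frob}{Proposition}
There are arbitrarily large primes $p$, totally split in $K$, with the following property. For every $v\mid p$ there is a function
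\[
m:\{\mbox{roots of $P_v$ in }\Qpb\}\to\ZZ
\]
such that
\begin{itemize}
\item[(a)] $m(\lambda)+m(p^3/\lambda)=3$, and
\item[(b)] if $y\in\Sigma_1$ and $W$ is a $G_K$-subquotient of $V_y$, then $\dim\gr^j_F\Dcr(W|_{G_{K_v}})$ is the number of eigenvalues $\lambda$ of $\phi$ on $\Dcr(W|_{G_{K_v}})$, counted with multiplicity, for which $m(\lambda)=j$.
\end{itemize}

\begin{proof}
For any prime $p$, let $H_p\subset\GL(R_p)$ be the Zariski closure of the image of $G_K$. It is reductive. By the level structure and Segment \ref{neat}, the roots of each $P_v$ generate a torsion-free group, so all Frobenius elements lie in the identity component of $H_p$. Hence $H_p$ is connected.

Let $n_p$ be the number of distinct weights of a maximal torus of $H_p$ on $R_p$. The elements of $H_p$ with exactly $n_p$ distinct eigenvalues form a dense open subset, stable under conjugation. Every open subgroup of $G_K$ is Zariski dense in $H_p$, so the complement meets the image of $G_K$ in an analytic set with empty interior, which has measure zero. By the Chebotarev theorem \cite[I.2.2]{Ser68}, the places $v$ for which $P_v$ has exactly $n_p$ distinct roots have density one. It follows that $n=n_p$ is independent of $p$. Since the places lying over totally split primes also have density one, there are arbitrarily large totally split $p$ such that $P_v$ has $n$ distinct roots for \emph{all} $v\mid p$.

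Fix such a $p$ and $v$. All representations of $H_p$ are crystalline at $v$, and $\Dcr$ is a fiber functor on them. Over $\Qpb$ we identify it with the forgetful functor. Then $\phi$ becomes an element of $H_p(\Qpb)$, and the Hodge filtration is split by a cocharacter $\mu$ of $H_p$ \cite[IV.2]{Saa}. Let $T$ be a maximal torus containing the semisimple part $\phi_s$. Conjugating $\mu$ does not change the dimensions of its weight spaces, so we may assume that $\mu$ lands in $T$. As $\phi$ has $n$ distinct eigenvalues, the map $\chi\mapsto\chi(\phi_s)$ is a bijection from the weights of $T$ on $R_p$ to the roots of $P_v$. We set
\[
m\big(\chi(\phi_s)\big)=\langle\chi,\mu\rangle .
\]
Then (b) holds for the subrepresentations of $R_p$. Both sides of (b) depend only on the semisimplification of $W$, so it holds in general.

Finally, $R_p\cong R_p^\vee(-3)$. So $\Qp(-3)$ is given by a character $\nu$ of $H_p$, and the weights are stable under $\chi\mapsto\nu-\chi$. Since $\nu(\phi_s)=p^3$ and $\langle\nu,\mu\rangle=3$, we obtain (a).
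\end{proof}

\segment{average}{Lemma}
Let $p$ be totally split in $K$ and prime to $S$, and let $W\subset V_y$ be a subrepresentation. Then there is a place $v\mid p$ at which
\[
t_v:=\sum_j j\cdot\dim\gr_F^j\Dcr(W|_{G_{K_v}})\ \ge\ \tfrac32\dim W.
\]

\begin{proof}
Let $t=\sum_{v\mid p}t_v$, and consider the character $\eta=\det\Ind_K^\QQ W$ of $G_\QQ$. It is crystalline at $p$, and its filtration jumps in degree $t$. So $\eta(t)$ is unramified at $p$, and has finite order by the Kronecker--Weber theorem. The value of $\eta$ on the geometric Frobenius at a large totally split prime $q$ thus has absolute value $q^t$. By purity, $t=\frac32[K:\QQ]\dim W$. There are $[K:\QQ]$ places above $p$, and the lemma follows.
\end{proof}

\section{A dimension count}\label{dimension}

\segment{linear}{}
In this section we work over an algebraically closed field of characteristic zero. Let
\[
D=D_3\oplus D_2\oplus D_1\oplus D_0
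\]
be a symplectic space, graded with dimensions $(1,c,c,1)$, in which $D_i$ is orthogonal to $D_j$ unless $i+j=3$. Let $\phi$ be a symplectic similitude such that each $D_j$ is a sum of generalized eigenspaces of $\phi$. Thus every $\phi$-stable subspace is graded.

Fix a filtered $\phi$-module $N$, and a quadruple of nonnegative integers
\[
(w_3,w_2,w_1,w_0)=(\ep,x,y,\ep')
\]
satisfying $\sum jw_j\ge\frac32\sum w_j$, that is,
\[
3\ep+x-y-3\ep'\ge0.
\tag{$*$}
\]
Let $Z\subset\Fl(D)$ be the closure of the constructible set of those $F$ for which there is a $\phi$-stable isotropic subspace $A\subset D$ with
\begin{itemize}
\item[(i)] $\dim(A\cap D_j)=w_j$ for all $j$,
\item[(ii)] $\dim\gr^j_FA=w_j$ for all $j$, and
\item[(iii)] $(A^\perp/A,\phi,F)\cong N$.
\end{itemize}

\segment{orbit}{Lemma}
Let $\phi$ be a similitude of a symplectic space $B$, and let $F,F'\in\Fl(B)$. If $(B,\phi,F)\cong(B,\phi,F')$, then there is an isomorphism which preserves the form.

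\begin{proof}
Let $g$ be an isomorphism. Its adjoint $g^*$ commutes with $\phi$, and carries $F'$ to $F$ because both filtrations are self-dual. So $s=g^*g$ is a self-adjoint automorphism of $(B,\phi,F)$. It has a square root $u$ which is a polynomial in $s$, and $gu^{-1}$ is the required isometry.
\end{proof}

\segment{count}{Proposition}
If $1\le c\le3$, then $\codim Z\ge c$.

\begin{proof}
We may assume that $Z$ is nonempty. Then $A^\perp/A$ has graded dimensions $(a',c',c',a')$, where
\[
a'=1-\ep-\ep'\ge0,\qquad c'=c-x-y\ge0.
\]
We bound the dimension of the set of pairs $(A,F)$ by taking the three conditions in turn.

A graded isotropic subspace satisfying (i) is determined by a subspace of dimension $x$ in $D_2$, together with a subspace of dimension $y$ in its annihilator in $D_1$. So $A$ depends on at most
\[
x(c-x)+y(c-x-y)=(x+y)c'+xy
\tag{1}
\]
parameters.

Fix $A$, and let $Q\subset\Sp(D)$ be its stabilizer. The filtrations satisfying (ii) form finitely many $Q$-orbits. Under the Killing form, the conormal space to the orbit of $F$ is $\mathfrak n\cap F^1\mathfrak{sp}(D)$, where $\mathfrak n$ is the Lie algebra of the unipotent radical of $Q$. Identify $\mathfrak{sp}(D)$ with $\Sym^2D$. Then $\mathfrak n=A\cdot A^\perp$, an extension of $A\otimes(A^\perp/A)$ by $\Sym^2A$, and $F^1\mathfrak{sp}(D)=\sum_{i+j=4}F^i\cdot F^j$. Two parabolic subgroups contain a common maximal torus, so there is a symplectic basis adapted to both $A$ and $F$. Counting monomials in this basis, and noting that $\ep a'=0$, we find that each orbit has codimension
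\[
\ep(2c'+1+x+y)+x(a'+c')+ya'+\tfrac12x(x+1).
\tag{2}
\]

Each orbit maps $Q$-equivariantly onto $\Fl(A^\perp/A)$, so the fibers all have the same dimension. By Lemma \ref{orbit}, condition (iii) confines the image of $F$ to one orbit of the centralizer of $\phi$ in $\Sp(A^\perp/A)$. This centralizer preserves the grading, so it lies in $\GL_{a'}\times\GL_{c'}$. When $a'=1$, condition (iii) therefore raises the codimension by at least
\[
\tfrac12(c'^2+5c'+2)-(1+c'^2)=\tfrac12c'(5-c').
\tag{3}
\]
When $a'=0$ we make no use of it.

Adding (2) and (3) and subtracting (1), we obtain $\codim Z\ge\delta$, where
\[
\delta=\ep(2c+1-x-y)+a'\Big(x+y+\tfrac12c'(5-c')\Big)+\tfrac12x(x+1)-y(c-y).
\]
If $\ep=1$, then
\[
\delta=2c+1-y(c+1-y)+\tfrac12x(x-1).
\]
For $c=1,2,3$ the term $y(c+1-y)$ is at most $1,2,4$, so $\delta$ is at least $2,3,3$. If $\ep'=1$, then \ref{linear}($*$) forces $x=c=3$ and $y=0$, so $\delta=6$. If $\ep=\ep'=0$, then \ref{linear}($*$) says that $x\ge y$, and $\delta$ takes the following values.
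\[
\begin{array}{c|cccccc}
(x,y) & (0,0) & (1,0) & (1,1) & (2,0) & (2,1) & (3,0)\\ \hline
c=1 & 2 & 2 & & & & \\
c=2 & 3 & 4 & 2 & 5 & & \\
c=3 & 3 & 5 & 3 & 7 & 4 & 9
\end{array}
\]
In every case $\delta\ge c$.
\end{proof}

\section{The case of symplectic monodromy}

\segment{symp}{Theorem}
In the setting of Segments \ref{setting} and \ref{fixed}, suppose that $\UU$ has Hodge numbers $(1,c,c,1)$ with $1\le c\le3$, and that its monodromy group is the full symplectic group. Then $\Sigma$ is not dense.

\begin{proof}
Suppose it is. Choose the set $\Sigma_1$ of Segment \ref{faltings} to be dense, and choose a large prime $p$ as in Proposition \ref{frob}.

For each $y\in\Sigma_1$, let $W_y\subset U_y$ be a maximal isotropic subrepresentation, possibly zero. Then $W_y^\perp/W_y$ has no nonzero isotropic subrepresentation. So the form is nondegenerate on each of its subrepresentations, and each has an orthogonal complement. Hence $W_y^\perp/W_y$ is semisimple. It is then isomorphic to a direct summand of $R_p$, and there are only finitely many possibilities for it.

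For each $y$, Lemma \ref{average} applied to $W_y$ provides a place $v\mid p$. After passing to a dense subset $\Sigma'\subset\Sigma_1$, we may assume that the following are independent of $y$:
\begin{itemize}
\item the place $v$, and the residue disk $\Omega$ of $y$ at $v$;
\item the Hodge numbers $w_j$ of $\Dcr(W_y)$ at $v$, which satisfy \ref{linear}($*$);
\item the isomorphism class of $N=\Dcr(W_y^\perp/W_y)\otimes\Qpb$;
\item the decomposition $D=D_U\oplus D_I$, by Lemma \ref{constant}.
\end{itemize}

Let $D_j\subset D_U\otimes\Qpb$ be the sum of the generalized eigenspaces of $\phi$ with $m(\lambda)=j$. Part (b) of Proposition \ref{frob}, applied to $U_y$, shows that these have dimensions $(1,c,c,1)$. Part (a) shows that $D_i$ is orthogonal to $D_j$ unless $i+j=3$. So $D_U\otimes\Qpb$ is as in Segment \ref{linear}.

For $y\in\Sigma'$, put $F=\Phi_v(y)\cap D_U$ and $A=\Dcr(W_y)\otimes\Qpb$. The subspace $A$ is isotropic and $\phi$-stable. It satisfies (ii) and (iii) by construction, and (i) by part (b) of Proposition \ref{frob} applied to $W_y$. Hence $F\in Z$. By Proposition \ref{count}, $\codim Z\ge c\ge r$. This contradicts Proposition \ref{transfer}.
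\end{proof}

\section{The case of smaller monodromy}\label{small}

\segment{covers}{}
Throughout this section we assume that $\Sigma$ is dense. Let $Y'$ be the normalization of $Y_\CC$. Since $\pi_1(Y^\circ(\CC))\to\pi_1(Y'(\CC))$ is surjective, every sub-local system of $\VV$ or $\VV_\CC$ on $Y^\circ$ extends to $Y'$. If it is compatible with the Hodge decomposition, so is its extension, by continuity.

\subsection*{Lemma}
No connected finite \'etale cover of $Y'$ admits a nonconstant morphism to a smooth hyperbolic curve, or to the moduli space $\mathcal A_{g,3}$ of principally polarized abelian varieties with level $3$ structure.

\begin{proof}
The cover is defined over a number field. After enlarging $K$ and $S$, it has a dense set of integral points: the points of $\Sigma$ lift to the normalization because it is finite and birational, and then to the cover by the Chevalley--Weil theorem. A morphism as in the statement may be spread out and specialized to one of the same kind over a number field. Its target would then have infinitely many integral points, contrary to the theorems of Siegel and Faltings \cite{Fal83}.
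\end{proof}

\segment{rankone}{Lemma}
We have $r\ne1$.

\begin{proof}
The period map of $\VV$ sends $Y'$ to a quotient $\Gamma\backslash\mathcal D$ of a period domain, where $\Gamma$ is the congruence subgroup of level $3$, which acts freely. By \cite[Theorem 1.1]{BBT}, a period map factors as a dominant algebraic morphism onto a quasi-projective variety, followed by a closed analytic immersion. If $r=1$, this variety is a curve, and $Y'$ maps to its normalization $C$. The curve $C$ carries a polarized integral variation of Hodge structure with nonconstant period map. Its connected monodromy group is therefore nontrivial and semisimple \cite{And92}. So $\pi_1(C)$ is nonabelian and $C$ is hyperbolic, contradicting Lemma \ref{covers}.
\end{proof}

\segment{shimura}{Lemma}
Let $\WW\subset\VV$ be a rational subvariation on $Y^\circ$, with monodromy group $G\neq1$. Then neither of the following can hold:
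\begin{itemize}
\item[(a)] the simple factors of $G_\CC$ have type $A$ or $C$, and $\Lie G$ has Hodge types among $(-1,1)$, $(0,0)$, $(1,-1)$;
\item[(b)] the simple factors of $G_\CC$ all have type $A_1$.
\end{itemize}

\begin{proof}
By \cite[Theorem 1]{And92}, $G$ is normal in the derived group of the generic Mumford--Tate group. So $\Lie G$ is a variation of Hodge structure of weight zero, and the Hodge structures of $\WW$ project to a connected conjugacy class $\mathcal D^+$ of homomorphisms from the Deligne torus to $G^{\mathrm{ad}}_{\mathbb R}$. They are nontrivial on each $\QQ$-simple factor, since otherwise that factor would be compact and its integral monodromy finite.

In case (a), $(G^{\mathrm{ad}},\mathcal D^+)$ is thus a connected Shimura datum. Data of types $A$ and $C$ are of abelian type \cite[2.3.10]{Del79}, so some arithmetic quotient of $\mathcal D^+$ has a quasi-finite map to some $\mathcal A_{g,3}$. A finite \'etale cover of $Y'$ maps holomorphically to this quotient. The map is nonconstant because the monodromy is infinite, and the composite to $\mathcal A_{g,3}$ is algebraic by Borel's theorem \cite{Bor}. This contradicts Lemma \ref{covers}.

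In case (b), each simple ideal of $\Lie G_\CC$ has Hodge types $(-k,k)$, $(0,0)$, $(k,-k)$ for some $k\ge0$. If $k\ge2$, Griffiths transversality shows that the line $F^k$ is flat, whereas the ideal is an irreducible local system. So we are in case (a).
\end{proof}

\segment{classify}{Proposition}
Suppose that $b\le3$, that $\Sigma$ is dense, and that $r\ge1$. Then $b=3$, $r=2$, and every fiber over $Y(\CC)$ is unitary.

\begin{proof}
By Lemma \ref{rankone}, $r\ge2$. By \cite[1.13]{Del87}, $\VV_\CC$ is a direct sum of complex variations of Hodge structure which are irreducible as local systems. Let $M$ be the summand containing $H^{3,0}$. By \ref{setting}(T),
\[
c:=\dim M^{2,1}\ge r\ge2.
\]
Either $M=\overline M$ or $M\cap\overline M=0$. In both cases $M+\overline M$ has rank at least $6$, and so has corank at most $2$. A conjugate of $M$ or $\overline M$ under an automorphism of $\CC$ is irreducible of rank at least $3$, so it maps to zero in the quotient. Hence $M+\overline M=\WW_\CC$ for a rational subvariation $\WW$. Let $G$ be the monodromy group of $\WW$. Since $\overline M$ is dual to $M$, the group $G_\CC$ acts faithfully and irreducibly on $M$.

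Suppose first that $M=\overline M$. Its Hodge numbers are then $(1,c,c,1)$ with $c=2$ or $3$. The proper connected irreducible subgroups of $\Sp_6$ are $\SL_2$ and $\SL_2\otimes\SO_3$, and those of $\Sp_8$ are $\SL_2$ and $\SL_2\otimes\SO_4$. These are excluded by Lemma \ref{shimura}(b), so $G$ is the full symplectic group. The complement $\WW^\perp$ has rank $0$ or $2$, and its monodromy is trivial by the same lemma. Hence $\WW=\UU$, contradicting Theorem \ref{symp}.

So $M\cap\overline M=0$, and $M$ has Hodge numbers $(1,c,e,0)$ with $c+e\le b\le3$. In particular $G_\CC$ lies in $\SL_3$ or $\SL_4$, and its factors have type $A$ or $C$. If $e=0$, then $\End M$ has only the Hodge types allowed in Lemma \ref{shimura}(a), which is impossible. Hence $b=3$, $r=c=2$, $e=1$, and $\VV_\CC=M\oplus\overline M$.

The connected irreducible subgroups of $\SL_4$ are $\SL_2$, $\SO_4$, $\Sp_4$ and $\SL_4$. The first two are excluded by Lemma \ref{shimura}(b). In the third case, the flat symplectic form $\psi$ on $M$ is unique up to a scalar, and so has pure Hodge type. It pairs $M^{3,0}$ with $M^{1,2}$, and $M^{2,1}$ with itself. For a local generator $\omega$ of $F^3$ and coordinate vector fields $\partial_i$, we then have $\psi(\omega,\partial_i\omega)=0$. Differentiating and antisymmetrizing gives $\psi(\partial_i\omega,\partial_j\omega)=0$. So the $\partial_i\omega$ span an isotropic subspace of $M^{2,1}$, and $r\le1$, which is false.

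Hence $G_\CC=\SL_4$, and $M\not\cong\overline M$. The endomorphism algebra of the local system $\VV$ therefore has dimension $2$, and complex conjugation exchanges the two nontrivial idempotents of its complexification. So it is an imaginary quadratic field, with eigenspaces $M$ and $\overline M$. By Segment \ref{covers}, it acts by Hodge endomorphisms on every fiber over $Y'$.
\end{proof}

\section{Finiteness}\label{finite}

\segment{hilbert}{The Hilbert scheme}
Fix $P$ and $b$, and put $n=P(1)-1$. Consider the open subscheme of the Hilbert scheme of $\PP^n_\ZZ$ which parametrizes smooth subschemes with Hilbert polynomial $P$ lying in no hyperplane. Over $\QQ$, the Calabi--Yau threefolds with $h^{2,1}=b$ form a union $H$ of its connected components. They are embedded by complete linear systems, by Kodaira vanishing.

The scheme $H$ is smooth. Indeed, deformations of $X$ are unobstructed \cite{Tia, Tod}, and $L$ and its sections extend because $H^2(\Oo_X)=H^1(L)=0$. The action map
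\[
a:\PGL_{n+1}\times H\to H\times H
\]
is proper, by the theorem of Matsusaka--Mumford on specializations of isomorphisms between nonruled polarized varieties \cite{MM}. Being affine, it is finite. Its nonempty fibers are torsors under finite group schemes in characteristic zero, so it is unramified. For a suitable integer $N_0$ divisible by $3$, the closure $\Hh$ of $H$ in our open subscheme is smooth over $\ZZ[1/N_0]$, and $a$ remains finite and unramified over $\ZZ[1/N_0]$.

Enlarge $S$ so that $N_0$ is invertible and $\Oo_S$ is principal. If $(\Xx,\mathcal L)$ is a model as in Segment \ref{i3}, then $H^0(\Xx,\mathcal L)$ is free of rank $n+1$. A basis embeds $\Xx$ in $\PP^n_{\Oo_S}$, and remains linearly independent on every fiber. So every member of $\mathrm{CY}_{P,b}(K,S)$ comes from a point of $\Hh(\Oo_S)$.

\segment{twists}{Lemma}
The points of $\Hh(\Oo_S)$ in one $\PGL_{n+1}(\overline K)$-orbit fall into finitely many $\PGL_{n+1}(K)$-orbits.

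\begin{proof}
If $y,y'$ are two such points, then $a^{-1}(y,y')$ is a finite unramified $\Oo_S$-scheme whose generic fiber is nonempty and of bounded degree. It has a point over an extension of bounded degree which is unramified outside $S$. By Hermite's theorem, all these extensions lie in one finite Galois extension $K'$. The orbits in question then inject into the first cohomology set of $\Gal(K'/K)$ with values in the finite stabilizer of $y$ in $\PGL_{n+1}(K')$.
\end{proof}

\segment{end}{Proof of Theorems \ref{i3} and \ref{i4}}
Let $b\le3$. By Lemma \ref{twists}, we may count isomorphism classes over $\overline K$, and so we may enlarge $K$. Let $\Bb\to\Hh$ be the finite \'etale cover which trivializes $(R^3f_*\ZZ_3)/\mathrm{torsion}$ modulo $3$. By Hermite's theorem, all points of $\Hh(\Oo_S)$ lift to $\Bb$ over the $S$-integers of one number field. After enlarging $K$ and $S$, we are therefore in the setting of Segment \ref{setting}.

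The Zariski closure of $\Bb(\Oo_S)$ in $\Bb_K$ has finitely many irreducible components. Let $Y$ be one of them. It has a dense set of rational points, so it is geometrically integral.

Suppose $r(Y)=0$. The Euler sequence, together with $H^1(\Oo_X)=0$ and the completeness of the linear system, shows that $H^0(X,T_{\PP^n}|_X)=\Lie\PGL_{n+1}$. So the kernel of the Kodaira--Spencer map of $H$ is the tangent space to the orbit. The orbits are the leaves of a foliation of $H(\CC)$, and $Y^\circ$ maps into one of them. The orbits are closed because $a$ is finite, so all of $Y$ maps into a single orbit. Thus $Y$ contributes one isomorphism class over $\overline K$.

Suppose instead $r(Y)\ge1$. By Proposition \ref{classify}, this cannot happen if $b\le2$. If $b=3$, the family over $Y$ has two moduli and all its fibers are unitary. This proves both theorems. \qed

\end{document}
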